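\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbb{E}}

\title{Catching a Robber with $n^{2/3+o(1)}$ Cops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The cop number of a graph is the least number of cops who can catch a robber moving along its edges. Meyniel conjectured that it is $O(\sqrt n)$ for connected graphs with $n$ vertices, and the weak form of his conjecture asks for a bound $O(n^{1-\delta})$ with some fixed $\delta>0$. We prove the weak conjecture, showing that $O(n^{2/3}\log^{5/3}n)$ cops always suffice. We also show that $O(\sqrt{nD}\log^{5/2}n)$ cops suffice when the diameter is $D$. For graphs of polylogarithmic diameter, this is Meyniel's bound up to a polylogarithmic factor.
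\end{abstract}

\section{Introduction}

The game of \emph{Cops and Robbers} is played on a finite connected graph $G$. First the cops choose their vertices, and then the robber chooses his. In each round, every cop moves along an edge or stays put, after which the robber does the same. All positions are visible, and several cops may share a vertex. The robber is caught if he is ever on the same vertex as a cop. The \emph{cop number} $c(G)$ is the least number of cops who can guarantee a capture. For example, a tree needs one cop and a cycle of length at least four needs two. The basic extremal question is how large $c(G)$ can be when $G$ has $n$ vertices.

The game goes back to Quilliot \cite{quilliot} and to Nowakowski and Winkler \cite{nw}, and the cop number to Aigner and Fromme \cite{af}. Incidence graphs of projective planes have cop number $\Omega(\sqrt n)$, and Meyniel conjectured in 1985 that $c(G)=O(\sqrt n)$ always holds; see \cite{frankl}. The assertion that $c(G)=O(n^{1-\delta})$ for some absolute constant $\delta>0$ is known as the \emph{weak}, or \emph{soft}, \emph{Meyniel conjecture} \cite{bb}.

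\subsection{Distance uniformity and pursuit}

One step of our proof resembles an argument of Lavrov, Loh, and Messegu\'e \cite{llm}. They study $\epsilon$-distance-uniform graphs, in which every vertex sees all but $\epsilon n$ of the others at one common distance $d$. To bound $d$, they treat the number of vertices as a budget that has to be shared between distance scales. One step down a breadth-first search tree leaves at most $\epsilon n$ of the possible destinations. More generally, the size of the smallest ball gains a factor of $\epsilon^{-1}$ each time the radius roughly triples. These factors multiply to at most $n$, so $d=2^{O(\log n/\log\epsilon^{-1})}$. Their Hanoi graphs show that this is tight when $\frac1n\le\epsilon\le\frac1{\log n}$, so the exponential growth of the radii cannot be avoided there.

We use a similar budget in pursuit, but we charge it for the steps of a random walker instead of the growth of balls. A step that cuts the possible destinations by a factor of $\epsilon^{-1}$ reveals $\log\epsilon^{-1}$ units of information about the destination. For any fixed time $u$, all the steps together reveal at most $\log n$ units about the walker's position at time $u$. In this form, the budget can be divided exactly among single steps, and no radius has to be multiplied.

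To see why this helps, imagine a cop who guesses where the robber will be at time $u$ and waits there. He is exposed to everything that is revealed about that position, and his guess survives with probability about $1/n$. Now imagine that he walks \emph{backward} along his guess of the robber's route. The time separating him from the robber then drops by two in each round. He is exposed to only every other term of the budget, so on average his guess survives with probability about $1/\sqrt n$. Section~\ref{sec:diameter} makes this precise.

\subsection{Previous results on the cop number}

Frankl \cite{frankl} proved that $c(G)=O(n\log\log n/\log n)$, and Chiniforooshan \cite{chin} improved this to $O(n/\log n)$. The best general bound we are aware of is
\[
	c(G)\le n\,2^{-(1-o(1))\sqrt{\log_2 n}},
\]
proved independently by Lu and Peng \cite{lp}, by Scott and Sudakov \cite{ss}, and by Frieze, Krivelevich, and Loh \cite{fkl}.

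That bound has the same source as the one in \cite{llm}. Cops are scattered at random with density about $\epsilon$, and the robber can escape them only if certain neighborhoods grow by a factor of $\epsilon^{-1}$ each time the radius doubles. This settles graphs of diameter up to about $2^{\log n/\log\epsilon^{-1}}$. In graphs of larger diameter, cops are assigned to guard long shortest paths. Balancing the two cases produces the exponent $\sqrt{\log n}$.

More is known for special classes. Meyniel's conjecture holds for graphs of diameter two \cite{lp}, for Abelian Cayley graphs \cite{bradshaw}, and for binomial random graphs \cite{bkl,pw}. The weak conjecture holds for expanders of bounded degree \cite{bhms}. For diameters three and four, Hosseini, Knox, and Mohar \cite{hkm} obtained the bounds $n^{4/7+o(1)}$ and $n^{3/5+o(1)}$. The exponents given by these methods tend to $1$ as the diameter grows.

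Several of our tools are borrowed. Guarding shortest paths is due to Aigner and Fromme \cite{af}. Choosing cops at random and taking a union bound is the method of \cite{bkl,fkl,lp,ss}. Pursuit of a random evader who cannot see the pursuer appears in the hunter and rabbit game of Adler et al.\ \cite{adler} and the gambler game of Komarov and Winkler \cite{kw}. Lemma~\ref{lemma:leash} extends the familiar device of chasing the robber to stop him from backtracking, and the change of measure in Lemma~\ref{lemma:retreat} is a standard use of relative entropy.

\subsection{Our results}

We prove the weak Meyniel conjecture with any $\delta<\frac13$. We deduce it from a bound in which the diameter no longer affects the exponent of $n$. In both theorems, $n\ge2$ and the implied constant is absolute.

\begin{theorem}
\label{thm:general}
Every connected graph $G$ with $n$ vertices satisfies
\[
	c(G)=O\big(n^{2/3}\log^{5/3}n\big).
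\]
\end{theorem}

\begin{theorem}
\label{thm:diameter}
Every connected graph $G$ with $n$ vertices and diameter $D$ satisfies
\[
	c(G)=O\big(\sqrt{nD}\,\log^{5/2}n\big).
\]
\end{theorem}

In particular, $c(G)\le n^{1/2+o(1)}$ whenever $D=n^{o(1)}$. This covers all graphs of bounded diameter, and all graphs whose vertex expansion is bounded away from zero. The exponent $\frac12$ is best possible here, because incidence graphs of projective planes have diameter three.

We do not prove Meyniel's conjecture itself. For graphs whose diameter is a power of $n$, a gap remains between the exponents $\frac12$ and $\frac23$.

\section{Bound in terms of the diameter}
\label{sec:diameter}

Throughout this section, $G$ is a connected graph with $n\ge2$ vertices and diameter $D$. Logarithms are natural. We set
\[
	K=\lceil\log n\rceil+1,\qquad L=KD,\qquad T=(K+4)L,
\]
and note that $K\ge2$.

We study a block of $T$ rounds, numbered $0,1,\dots,T-1$. The robber is at $x_s$ when round $s$ begins, and he moves to $x_{s+1}$ at its end. We call $(x_0,\dots,x_T)$ a \emph{$T$-path} if its vertices are distinct and consecutive ones are adjacent.

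A \emph{plan} for a cop who starts at a vertex $y$ specifies, for each $s<T$ and each history $(x_0,\dots,x_s)$, the vertex $y_s$ to which he moves in round $s$. The vertex $y_s$ must be equal or adjacent to $y_{s-1}$, where $y_{-1}=y$. The plan \emph{catches} $(x_0,\dots,x_T)$ if $y_s\in\{x_s,x_{s+1}\}$ for some $s$.

We first show that one cop has a good chance of catching a random $T$-path whose distribution he knows. We then find a small set of plans that catches every $T$-path, and finally we force the robber to follow a $T$-path.

\subsection{One cop against a random path}

In this subsection, we assume that $G$ contains a $T$-path, so that $L<n$. Let $X=(X_0,\dots,X_T)$ be a random $T$-path with an arbitrary distribution, and write $F_s=(X_0,\dots,X_s)$ for its history.

We use Shannon entropy $H$ and conditional mutual information $I$; see \cite{ct}. Recall that, for random variables with finitely many values,
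\begin{equation}
\label{eq:information}
	I(A;B\mid C)=H(B\mid C)-H(B\mid A,C)=\E\log\frac{\Pr(A\mid B,C)}{\Pr(A\mid C)}\ge0.
\end{equation}

The cop needs to find the robber's route, but he does not need to know exactly when the robber will reach each point of it. We therefore blur the time. Let $\xi$ be uniform on $\{0,1,\dots,L-1\}$ and independent of $X$. For $0\le u\le T-L$ and $0\le s<T$, define
\[
	Z_u=X_{u+\xi},\qquad \iota(s,u)=I(X_{s+1};Z_u\mid F_s).
\]
Thus $\iota(s,u)$ is the amount that the robber's move in round $s$ reveals about $Z_u$. Our first lemma is the budget promised in the introduction.

\begin{lemma}
\label{lemma:budget}
For every $u$ with $0\le u\le T-L$, we have $\sum_{s=0}^{T-1}\iota(s,u)\le\log(n/L)$.
\end{lemma}
\begin{proof}
By \eqref{eq:information}, $\iota(s,u)=H(Z_u\mid F_s)-H(Z_u\mid F_{s+1})$. The sum therefore equals $H(Z_u\mid F_0)-H(Z_u\mid F_T)$. The first term is at most $\log n$, since $Z_u$ is a vertex. Given the whole path, $Z_u$ is uniform on the $L$ distinct vertices $X_u,\dots,X_{u+L-1}$, so the second term is $\log L$.
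\end{proof}

Next we describe the cop's timetable. A \emph{schedule} is a triple of integers $(b,z,h)$, together with the round $a=b-D$ and the function
\[
	u(s)=h-\max\{0,s-b\}\qquad(a\le s\le z),
\]
which satisfies
\begin{equation}
\label{eq:schedule}
	D\le b<z<T,\qquad b<h\le T-L,\qquad 0\le u(z)\le z-L+1.
\end{equation}
Informally, the cop guesses $Z_h$ in round $a$ and has reached his guess by round $b$. He then walks backward, guessing $Z_{h-1},Z_{h-2},\dots$, until round $z$. The conditions \eqref{eq:schedule} say that he starts ahead of the robber and finishes behind him. The \emph{cost} of the schedule is
\[
	\kappa=\sum_{s=a}^{z}\iota\big(s,u(s)\big).
\]

\begin{lemma}
\label{lemma:retreat}
If some schedule has cost $\kappa$, then for every starting vertex there is a plan that catches $X$ with probability at least $e^{-\kappa}$.
\end{lemma}
\begin{proof}
Write $V_s=Z_{u(s)}$ for $a\le s\le z$. The cop cannot observe these variables, but he knows their joint distribution with $X$. He uses private randomness to draw guesses $W_a,\dots,W_z$, as follows. Suppose that he has seen the history $f_s=(x_0,\dots,x_s)$.
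\begin{itemize}
\item In round $s=a$, he draws $W_a$ from the distribution of $V_a$ given $F_a=f_a$.
\item In round $s$ with $a<s\le z$, if his previous guess was $w_{s-1}$, he draws $W_s$ from the distribution of $V_s$ given $F_s=f_s$ and $V_{s-1}=w_{s-1}$.
\end{itemize}
If the conditioning event ever has probability zero, he gives up and stays put from then on. He also stays put before round $a$ and after round $z$.

For $a<s\le b$ we have $V_s=V_{s-1}$, and so $W_s=W_{s-1}$. The cop uses the $D$ rounds $a,\dots,b-1$ to walk to $W_a$. For $s>b$, the vertices $V_s$ and $V_{s-1}$ are always adjacent, and hence so are $W_s$ and $W_{s-1}$. Unless he has given up, the cop can therefore stand on $W_s$ after his move in every round $s$ with $b\le s\le z$, and he does so.

To analyze this rule, consider a second random process, in which the robber cooperates. In it, the history $F_a$ has its true distribution, and the guesses are drawn as above. However, in each round $s$ with $a\le s\le z$, the robber's next vertex is drawn from the distribution of $X_{s+1}$ given both $F_s=f_s$ and $V_s=w_s$. Let $M$ be the distribution of the outcome
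\[
	\omega=(x_0,\dots,x_{z+1},w_a,\dots,w_z)
\]
of this process. We claim that under $M$:
\begin{enumerate}
\item[(i)] for $a\le s\le z$, the pair $(f_{s+1},w_s)$ is distributed as $(F_{s+1},V_s)$;
\item[(ii)] for $a<s\le z$, the triple $(f_s,w_{s-1},w_s)$ is distributed as $(F_s,V_{s-1},V_s)$.
\end{enumerate}
Indeed, $(f_a,w_a)$ is distributed as $(F_a,V_a)$ by construction. Whenever $(f_s,w_s)$ is distributed as $(F_s,V_s)$, the rule for the robber's move gives (i) for $s$. If $s<z$, the rule for the next guess then gives (ii) for $s+1$, which implies that $(f_{s+1},w_{s+1})$ is distributed as $(F_{s+1},V_{s+1})$. This proves the claim by induction. It also shows that the second process never conditions on an event of probability zero.

Let $\Omega$ be the set of outcomes with $M(\omega)>0$. We check that the robber is caught in every $\omega\in\Omega$. Since $h>b$ and the vertices of $X$ are distinct, $V_b$ never lies in $\{X_0,\dots,X_b\}$. Since $u(z)+\xi\le z$, the vertex $V_z$ always lies in $\{X_0,\dots,X_z\}$. By (i), we have $w_b\notin\{x_0,\dots,x_b\}$ and $w_z\in\{x_0,\dots,x_z\}$. So there is an $s$ with $b<s\le z$ such that
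\[
	w_{s-1}\notin\{x_0,\dots,x_{s-1}\},\qquad w_s\in\{x_0,\dots,x_s\}.
\]
By (ii), there are a $T$-path $x'$ beginning with $x_0,\dots,x_s$ and an index $j$ such that $w_s=x'_j$ and $w_{s-1}=x'_{j+1}$. The vertices of $x'$ are distinct, so the two displayed conditions give $j+1\ge s$ and $j\le s$. If $j=s$, then $w_s=x_s$, and the cop steps onto the robber in round $s$. If $j=s-1$, then $w_{s-1}=x_s$, and the robber steps onto the cop in round $s-1\ge b$.

It remains to show that the real game is likely enough to have its outcome in $\Omega$. For $\omega\in\Omega$, let $Q(\omega)$ be the probability of $\omega$ in the real game, where $X$ is independent of the cop's private randomness. Write $M(\omega)$ and $Q(\omega)$ as products of conditional probabilities, in the order of play. The factor for $f_a$ and the factors for the guesses are the same in both products, so
\[
	\frac{M(\omega)}{Q(\omega)}=\prod_{s=a}^{z}\frac{\Pr(X_{s+1}=x_{s+1}\mid F_s=f_s,\ V_s=w_s)}{\Pr(X_{s+1}=x_{s+1}\mid F_s=f_s)}.
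\]
The factor with index $s$ depends only on $(f_{s+1},w_s)$. By (i) and \eqref{eq:information}, the expectation of its logarithm under $M$ is $I(X_{s+1};V_s\mid F_s)=\iota(s,u(s))$. Hence $\E_M\log(M/Q)=\kappa$, and Jensen's inequality gives
\[
	\sum_{\omega\in\Omega}Q(\omega)=\E_M\frac{Q}{M}\ge\exp\Big(-\E_M\log\frac{M}{Q}\Big)=e^{-\kappa}.
\]

So the randomized rule catches $X$ with probability at least $e^{-\kappa}$. The cop may make his random draws in advance, one for each situation that could arise, and each result of these draws determines a plan. At least one such plan does as well as the average.
\end{proof}

A cop who only waits at one guess may have to pay the whole budget of Lemma~\ref{lemma:budget}. A cop who walks backward pays for the pairs $(s,u)$ on a single line $s+u=\text{constant}$. Both $s$ and $u$ are close to the meeting time, so as that time varies, there are about twice as many such lines as values of $u$. This is the reason that some schedule costs only half of the budget.

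\begin{lemma}
\label{lemma:half}
Some schedule has cost at most $\frac12\log(n/L)+5$.
\end{lemma}
\begin{proof}
For each choice of
\[
	t\in\{2L,2L+1,\dots,(K+2)L-1\},\qquad\sigma\in\{0,1\},\qquad m\in\{1,\dots,K\},
\]
we set
\[
	b=t-mD,\qquad z=t+L,\qquad h=t+\sigma+mD.
\]
There are $2K^2L$ choices. For $s\ge b$ we have $u(s)=2t+\sigma-s$.

Each choice is a schedule. Since $D\le mD\le L$, we have $D\le L\le b<z<(K+3)L<T$ and $b<h\le(K+3)L=T-L$. Also, $u(z)=t+\sigma-L$ lies between $0$ and $t+1=z-L+1$.

We now count how often a fixed term $\iota(s,u)$ occurs in the costs of these schedules.
\begin{itemize}
\item If it occurs with $s\ge b$, then $s+u=2t+\sigma$. This determines $t$ and $\sigma$, so there are at most $K$ such occurrences, one for each $m$.
\item If it occurs with $b-D\le s<b$, then $u=h$, and so
\[
	2mD<u-s-\sigma\le(2m+1)D.
\]
For each $\sigma$, this determines $m$, and then $u=h$ determines $t$. There are at most two such occurrences.
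\end{itemize}

Let $B=\log(n/L)$, so that $0<B\le K$. There are at most $T$ values of $u$. By Lemma~\ref{lemma:budget} and the nonnegativity of $\iota$, the costs of our schedules sum to at most $(K+2)TB$. Their average is at most
\[
	\frac{(K+2)(K+4)L}{2K^2L}\,B=\Big(\frac12+\frac3K+\frac4{K^2}\Big)B\le\frac B2+5.\qedhere
\]
\end{proof}

\subsection{Many cops against the robber}

The real robber is not random, and he can see the cops. Both difficulties disappear once we have a set of plans that catches every $T$-path. Let
\[
	p=e^{-5}\sqrt{L/n},\qquad N=\left\lfloor\frac{(T+1)\log n}{p}\right\rfloor+1.
\]

\begin{lemma}
\label{lemma:team}
Wherever $N$ cops start, they can be given plans such that every $T$-path is caught by at least one of them.
\end{lemma}
\begin{proof}
We may assume that $G$ contains a $T$-path. Fix a starting vertex $y$. Consider the finite zero-sum game in which one player chooses a plan starting at $y$, the other chooses a $T$-path, and the first player wins if the plan catches the path. By Lemmas~\ref{lemma:retreat} and~\ref{lemma:half}, every distribution on $T$-paths can be answered by a plan that wins with probability at least $p$. By von Neumann's minimax theorem, there is a single distribution $\pi_y$ on plans that catches each fixed $T$-path with probability at least $p$.

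Independently for each cop, draw a plan from $\pi_y$, where $y$ is that cop's starting vertex. A fixed $T$-path escapes all $N$ plans with probability at most
\[
	(1-p)^N\le e^{-pN}<n^{-(T+1)}.
\]
There are at most $n^{T+1}$ $T$-paths, so with positive probability none of them escapes.
\end{proof}

These plans are deterministic, so it does not matter how the robber chooses his moves: he is caught in any block of $T$ rounds during which he follows a $T$-path. A second team of cops can make sure that such a block occurs.

\begin{lemma}
\label{lemma:leash}
A team of $T$ cops can play so that, if the robber is never caught, then from some round on, every $T+1$ consecutive positions of the robber are distinct.
\end{lemma}
\begin{proof}
The cops maintain a list of vertices in which consecutive entries are equal or adjacent. At the start of each round, the list has at least $T+1$ entries, cop $j$ stands on entry $j$ for $1\le j\le T$, and the robber stands on the last entry. Initially, all the cops stand on one vertex $v$, and the list consists of $T$ copies of $v$ followed by the remaining vertices of a path from $v$ to the robber.

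In each round, every cop advances to the next entry, and the first entry is deleted. The list now has at least $T$ entries, and the cops occupy the first $T$ of them. Then the robber moves or stays put, and there are two cases.
\begin{itemize}
\item If his new position is not in the list, we append it. The list has the same length as at the start of the round.
\item If his new position is in the list, we delete everything after its first occurrence. That occurrence is not among the first $T$ entries, since he has not been caught. The list still has at least $T+1$ entries, and it is shorter than at the start of the round.
\end{itemize}

The second case can occur only finitely many times. After its last occurrence, every round appends the robber's position and deletes the oldest entry, so eventually the list consists of his most recent positions. From then on, it contains at least his last $T$ positions whenever he moves, and he moves to a vertex outside it.
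\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
We use $T+N$ cops, of whom $T$ follow Lemma~\ref{lemma:leash}. Divide the game into consecutive blocks of $T$ rounds. At the start of each block, the other $N$ cops take plans from Lemma~\ref{lemma:team} for their current positions, and follow them during that block.

Suppose that the robber is never caught. By Lemma~\ref{lemma:leash}, his positions in every sufficiently late block form a $T$-path. One of the $N$ plans catches that path, which is a contradiction. Hence $c(G)\le T+N$.

Finally, $K=O(\log n)$ and $T=O(K^2D)$, so
\[
	N=O\left(K^2D\cdot K\cdot\sqrt{\frac{n}{KD}}\right)=O\big(\sqrt{nD}\,\log^{5/2}n\big).
\]
Since $D\le\sqrt{nD}$, the same bound holds for $T$.
\end{proof}

\section{General bound}

To pass to arbitrary graphs, we reduce the diameter in the usual way \cite{frankl,lp,ss}, using the following result.

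\begin{lemma}[Aigner and Fromme \cite{af}]
\label{lemma:guard}
Let $P$ be a shortest path between two vertices of a connected graph. One cop can play so that, after finitely many rounds, the robber is caught no later than the cop's next move whenever he is on $P$.
\end{lemma}

Once $P$ is guarded, the robber is confined to one component $G'$ of $G-V(P)$. Another $c(G')$ cops can then walk to the starting positions of a winning strategy for $G'$, and play that strategy. Therefore
\begin{equation}
\label{eq:guard}
	c(G)\le1+\max_{G'}c(G'),
\end{equation}
where $G'$ ranges over the components of $G-V(P)$, and the maximum is $0$ if there are none.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $n\ge2$ and an integer $d\ge1$. By Theorem~\ref{thm:diameter}, there is an absolute constant $C$ such that every connected graph with at most $n$ vertices and diameter at most $d$ has cop number at most
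\[
	A=C\sqrt{nd}\,\log^{5/2}n.
\]
We take $C$ large enough that $A\ge1$, which covers the graph with one vertex.

We show by induction on $k\le n$ that every connected graph with $k$ vertices has cop number at most $k/d+A$. If its diameter is at most $d$, this follows from the choice of $A$. Otherwise, it has a shortest path $P$ with more than $d$ vertices. Every component left after deleting $P$ has at most $k-d$ vertices, so by \eqref{eq:guard} and the inductive hypothesis, the cop number is at most
\[
	1+\frac{k-d}{d}+A=\frac kd+A.
\]

Now take $k=n$ and $d=\big\lceil n^{1/3}/\log^{5/3}n\big\rceil$. The quantity being rounded is bounded away from zero, so $d=\Theta(n^{1/3}/\log^{5/3}n)$, and
\[
	c(G)\le\frac nd+C\sqrt{nd}\,\log^{5/2}n=O\big(n^{2/3}\log^{5/3}n\big).\qedhere
\]
\end{proof}

\end{document}
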